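# Differential forms in the cdh topology without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cdh and eh cohomology of differential forms on a regular scheme of characteristic $p$ equals the Zariski cohomology, in all degrees and dimensions. We also prove the Künneth formula for this cohomology on arbitrary schemes over a perfect field. Neither proof uses resolution of singularities. Finiteness for singular varieties is shown to follow from a weak form of local uniformization. We apply these results to Milne's correcting factor and to crystalline cohomology.

## 1. Introduction

All rings are $\mathbb F_p$-algebras, all schemes are quasi-compact and quasi-separated, and $k$ is a perfect field of characteristic $p$. A *variety* is a separated $k$-scheme of finite type. We write $\Omega^j$ for forms over $\mathbb F_p$, which on $k$-schemes are the same as forms over $k$. Put
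$$\underline\Omega^j(X)=R\Gamma(X_{\rm cdh},\Omega^j).$$
This is the analogue in characteristic $p$ of the cohomology of the Du Bois complex.

Geisser's conjectural formula [Ge] for the special value at $s=n$ of the zeta function of a variety $X/\mathbb F_q$ contains a factor $q^{\chi_c(X,n)}$, where
$$\chi_c(X,n)=\sum_{0\le j<n}\sum_i(-1)^{i+j}(n-j)\dim_{\mathbb F_q}H^i_c(X_{\rm eh},\Omega^j).$$
Morin [Mo] identified this factor with the Euler characteristic of derived de Rham cohomology. Both authors assume a strong form $R(d)$ of resolution of singularities in dimension $\le d$: resolutions exist, and every modification of a smooth variety is dominated by a sequence of blow-ups in smooth centres. They need $R(d)$ even to show that, for smooth projective $X$, the factor is defined and equals Milne's.

### Previous results

The comparison of $\underline\Omega^j(X)$ with $R\Gamma(X,\Omega^j)$ for smooth $X$, and finiteness for proper $X$, were proved under $R(d)$ in [Ge, Theorem 4.7, Corollary 4.8]. Ertl, Shiho and Sprang [ESS] construct integral $p$-adic cohomology for singular varieties under similar hypotheses. The best unconditional results known to me are the following.

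* Huber, Kebekus and Kelly [HKK] proved the comparison for $H^0$. Huber and Kelly [HK] described $H^0$ on singular varieties using valuation rings.
* Bachmann, Elmanto and Morrow [BEM, EM] proved the comparison for the logarithmic sheaves $\Omega^j_{\log}$, using $K$-theory.
* Chatzistamatiou and Rülling [CR] proved $Rf_*\mathcal O_Y=\mathcal O_X$ for projective birational maps between excellent regular schemes.
* Bartenwerfer [Ba] and van der Put [vdP] proved that the sheaf of functions of norm $<1$ is acyclic on rigid polydiscs. This is the analytic counterpart of the case $j=0$ of our §3. Merici, Rülling and Saito [MRS] use it to avoid resolution, and ask for an analogue for forms in their setting.

### New results

**Theorem A.** *Let $X$ be regular Noetherian, or smooth over a valuation ring. For every $j$, the maps*
$$R\Gamma(X_{\rm Zar},\Omega^j)\to R\Gamma(X_{\rm cdh},\Omega^j)\to R\Gamma(X_{\rm eh},\Omega^j)$$
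*are quasi-isomorphisms.*

**Theorem B.** *For arbitrary $k$-schemes $X$ and $Y$, the exterior product is a quasi-isomorphism*
$$\bigoplus_{a+b=j}\underline\Omega^a(X)\otimes_k\underline\Omega^b(Y)\xrightarrow{\ \sim\ }\underline\Omega^j(X\times_kY).$$

Let $U(d)$ be the following statement: every valuation ring containing $k$, of a finitely generated field of transcendence degree $\le d$ over $k$, is a filtered colimit of smooth $k$-algebras. It is implied by Zariski's local uniformization.

**Theorem C.** *Assume $U(d)$. Let $R$ be a finitely generated $k$-algebra and $X$ a proper $R$-scheme with $\dim X\le d$. Then every $H^i\underline\Omega^j(X)$ is a finite $R$-module. In particular, $H^i_c(X_{\rm eh},\Omega^j)$ is finite-dimensional for every variety $X$ of dimension $\le d$.*

**Corollary D.** *Let $X$ be a variety over $\mathbb F_q$, and let $\mathcal L_n=L\Omega^*_{\mathcal O^{\rm eh}/\mathbb Z}/F^n$ be Morin's complex.*

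1. *If $X$ is smooth, then $R\Gamma(X_{\rm Zar},L\Omega^*_{X/\mathbb Z}/F^n)\simeq R\Gamma(X_{\rm eh},\mathcal L_n)$. If $X$ is smooth and proper, Geisser's factor is defined and equals Milne's.*
2. *Whenever the groups defining $\chi_c(X,n)$ are finite, $R\Gamma_c(X_{\rm eh},\mathcal L_n)$ is bounded with finite cohomology, and*
$$\prod_i|H^i_c(X_{\rm eh},\mathcal L_n)|^{(-1)^i}=q^{\chi_c(X,n)}.$$
3. *The finiteness in (2) holds if $U(\dim X)$ does.*

Corollary E in §7 extends integral crystalline cohomology to all varieties, with a Künneth formula.

Theorems A and B and Corollary D(1), (2) are unconditional. I do not prove finiteness for all singular varieties unconditionally: Theorem C reduces it to a statement about one valuation at a time. Nor do I prove the special value conjecture itself.

Theorem A is reduced to the projective line over a valuation ring of rank one. There it follows from a Cauchy integral formula for absolute differential forms and an estimate for traces. For Theorem B, we show that Frobenius acts injectively on the first possible obstruction. An ultrapower supplies the formal liftings that local uniformization would otherwise provide.

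## 2. Preliminaries

Functors take values in the derived $\infty$-category. A functor is *finitary* if it turns cofiltered limits of schemes with affine transition maps into colimits. We use the following known facts.

**(P1)** The functor $\underline\Omega^j$ is a finitary cdh sheaf. In particular it has Mayer–Vietoris sequences for finitely presented abstract blow-ups, and $\underline\Omega^j(X)=\underline\Omega^j(X_{\rm red})$. See [SV] and [EHIK, §2].

**(P2)** Henselian valuation rings form a conservative family of points for the cdh topology [GK]. Thus $\underline\Omega^j(V)=\Omega^j_V$ for such a ring $V$. A finitary cdh sheaf on $S$-schemes that is uniformly cohomologically bounded below is zero if it vanishes on all valuation rings over $S$.

**(P3)** For a valuation ring $V$, the cotangent complex $L_V$ over $\mathbb F_p$ is a flat module in degree zero [GR, 6.5.8, 6.5.21], [KST, Corollary A.4]. So $\Omega^j_V$ is flat and embeds in $\Omega^j_{\operatorname{Frac}V}$.

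**(P4)** (Gabber.) Let $W\subset W'$ be an extension of valuation rings whose fraction field extension is purely inseparable of degree $p$. Then $W'$ is a filtered union of subalgebras $W[y]\cong W[z]/(z^p-y^p)$ [KST, Theorem A.3].

**(P5)** The functor $X\mapsto R\Gamma(X_{\rm perf},\mathcal O)$ is a cdh sheaf [BS, §4].

**(P6)** For a finite separable field extension, the trace on forms is compatible under $d\log$ with the norm on Milnor $K$-theory [GS, §9.5]. Hence the trace of a *logarithmic form* $d\log b_1\wedge\dots\wedge d\log b_j$ is a sum of logarithmic forms.

**Lemma 2.1.**

(a) *If all local rings of $X$ are valuation rings, then $R\Gamma(X,\Omega^j)\simeq\underline\Omega^j(X)$.*

(b) *If $A\to B$ is étale or a localization, then $\underline\Omega^j(A)\otimes_AB\simeq\underline\Omega^j(B)$.*

(c) *For every $X$, we have $\underline\Omega^j(X)\simeq R\Gamma(X_{\rm eh},\Omega^j)$.*

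*Proof.* (a) Both sides are Nisnevich sheaves on $X$. The henselian local rings of étale $X$-schemes are valuation rings, so the stalks agree by (P2).

(b) For étale $B$, compare the finitary cdh sheaves $X\mapsto\underline\Omega^j(X)\otimes_AB$ and $X\mapsto\underline\Omega^j(X\otimes_AB)$ on $A$-schemes. They agree on valuation rings by (a), hence everywhere by (P2). Localizations follow by passing to colimits.

(c) By (b), $\underline\Omega^j$ is quasi-coherent on each small étale site. It therefore satisfies étale descent as well as cdh descent, so it is an eh sheaf. The map $\Omega^j\to\underline\Omega^j$ is a cdh-local equivalence, hence an eh-local one. ∎

For a prime $\mathfrak p$ of a valuation ring $W$, put
$$\Omega^j(W,\mathfrak p)=\ker(\Omega^j_W\to\Omega^j_{W/\mathfrak p})=\mathfrak p\,\Omega^j_W+d\mathfrak p\wedge\Omega^{j-1}_W.$$
Also put $\Omega^j(W,W)=\Omega^j_W$. We have $\mathfrak p=\mathfrak pW_{\mathfrak p}$, and $s^{-1}da=d(a/s)+(a/s^2)\,ds$ for $a\in\mathfrak p$ and $s\notin\mathfrak p$. With (P3), this gives
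$$\Omega^j(W,\mathfrak p)=\Omega^j(W_{\mathfrak p},\mathfrak p).\tag{1}$$
The next lemma is a form of Milnor excision; compare [HK] and [EHIK].

**Lemma 2.2.** *Let $s\in A$ and let $J\subset\bigcap_ns^nA$ be an ideal. Then $s$ acts invertibly on the fibre of $\underline\Omega^j(A)\to\underline\Omega^j(A/J)$.*

*Proof.* By (P2) we may assume that $A=W$ is a valuation ring. The fibre is then $\Omega^j(W,\sqrt J)$. The claim is clear if $s$ is zero or a unit. Otherwise $\bigcap s^nW$ is a prime ideal not containing $s$. So $\sqrt J$ is a prime not containing $s$, and (1) applies. ∎

## 3. A Cauchy estimate for absolute forms

A *valued field* is a field with a nontrivial non-archimedean real absolute value. It need not be complete. We write $F^\circ$ for its valuation ring.

Following Temkin [Te], define the *Kähler seminorm* on $\Omega^j_F$ by
$$\|\omega\|=\inf\Big\{\max_i|a_i|\ :\ \omega=\sum_i a_i\lambda_i\ \text{with }a_i\in F\text{ and }\lambda_i\text{ logarithmic}\Big\}.$$
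It is ultrametric and submultiplicative for $\wedge$. It satisfies $\|a\omega\|=|a|\,\|\omega\|$, and it does not increase under extensions of valued fields.

**Lemma 3.1.** *If $\mathfrak m$ is the maximal ideal of $F^\circ$, then $\Omega^j(F^\circ,\mathfrak m)=\{\omega:\|\omega\|<1\}$.*

*Proof.* The left side is spanned by forms $a\,db_1\wedge\dots\wedge db_j$ with all entries in $F^\circ$ and at least one in $\mathfrak m$. These have seminorm $<1$.

Conversely, consider $a\,d\log b_1\wedge\dots\wedge d\log b_j$ with $|a|<1$ and $j\ge1$. If $|F^\times|$ is dense, then $F^\times$ is generated by the elements $b$ with $|a|^{1/j}<|b|\le1$. By multilinearity we may assume that all $b_i$ are of this kind, and then $a/(b_1\cdots b_j)\in\mathfrak m$. If $|F^\times|$ is discrete, we may assume that the $b_i$ are units, except for at most one, which is a uniformizer $\pi$. Now use $a\,d\log\pi=(a/\pi)\,d\pi$. ∎

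Every $\eta\in\Omega^{j+1}_{F(T)}$ is uniquely $\alpha+dT\wedge\beta$ with $\alpha\in F(T)\otimes_F\Omega^{j+1}_F$ and $\beta\in F(T)\otimes_F\Omega^j_F$.

**Lemma 3.2.** *Give $F(T)$ the Gauss absolute value with $|T|=r$. If $\eta=\alpha+dT\wedge\beta$ and $\beta=\sum T^n\beta_n$ is a polynomial, then $r^{n+1}\|\beta_n\|\le\|\eta\|$ for all $n$.*

*Proof.* On $F[T]\otimes_F\Omega^*_F$ put $\|\sum T^n\gamma_n\|'=\max r^n\|\gamma_n\|$. The usual proof of Gauss's lemma gives $\|P\gamma\|'=|P|\,\|\gamma\|'$ for $P\in F[T]$. So $\|\cdot\|'$ extends to $F(T)\otimes_F\Omega^*_F$. Set
$$\|\alpha+dT\wedge\beta\|'=\max(\|\alpha\|',\,r\|\beta\|').$$
This seminorm is submultiplicative, and $\|dP\|'\le|P|$ for $P\in F[T]$. Logarithmic forms therefore satisfy $\|\lambda\|'\le1$. Hence $\|\cdot\|'\le\|\cdot\|$. ∎

**Lemma 3.3 (traces).** *Let $F'$ be a finite separable extension of a valued field $F$, and let $\omega\in\Omega^j_{F'}$. If $\|\omega\|_w<1$ for every extension $w$ of the absolute value to $F'$, then $\|\operatorname{Tr}\omega\|<1$.*

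*Proof.* For each $w$, write $\omega=\sum_ia_{w,i}\lambda_{w,i}$ with $|a_{w,i}|_w<1$. By weak approximation, choose elements $e_w\in F'$ with sum $1$, such that $e_w$ is close to $1$ at $w$ and close to $0$ at the other extensions. Then $\omega=\sum e_wa_{w,i}\lambda_{w,i}$. So we may assume that $\omega=a\lambda$, with $\lambda$ logarithmic and $|a|_w<1$ for all $w$.

Choose $r>1$ with $r|a|_w\le1$ for all $w$, and give $F(T)$ the Gauss absolute value with $|T|=r$. The polynomial $N=\operatorname{Norm}(1+aT)$ has $|N|=1$ and $N(0)=1$. By (P6), the form
$$\theta=\operatorname{Tr}_{F'(T)/F(T)}\big(d\log(1+aT)\wedge\lambda\big)$$
has $\|\theta\|\le1$. The $dT$-component of $N\theta$ is $\operatorname{Tr}\big(\tfrac{N}{1+aT}\,a\lambda\big)$. This is a polynomial in $T$ with constant term $\operatorname{Tr}\omega$. Lemma 3.2 gives $r\|\operatorname{Tr}\omega\|\le1$. ∎

For a field $L$, the quotient of $\Omega^{j+1}_{L(t)}$ by $L(t)\otimes_L\Omega_L^{j+1}$ is canonically $\Omega^1_{L(t)/L}\otimes_L\Omega^j_L$. The ordinary residue at a closed point $x\in\mathbb P^1_L$ thus gives a map
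$$\operatorname{Res}_x:\Omega^{j+1}_{L(t)}\to\Omega^j_L.$$
These maps satisfy the residue theorem and are compatible with traces [Ta].

Let $s\in L$. If $\omega$ is regular at $s$, respectively at $\infty$, then
$$\operatorname{Res}_s\big(d\log(t-s)\wedge\omega\big)=s^*\omega,\qquad \operatorname{Res}_\infty\big(d\log(t-s)\wedge\omega\big)=-\infty^*\omega.\tag{2}$$
To see this, use the coordinates $t-s$ and $1/t$. Here $d$ is the absolute differential, so $d\log(t-s)$ includes a term in $ds$.

**Lemma 3.4 (residues).** *Let $L$ be a valued field, let $f\in L(t)$ with $df/dt\ne0$, and let $\eta\in\Omega^{j+1}_{L(t)}$. Assume that:*

* *$\|\eta\|<1$ for every extension of the absolute value to $L(t)$ with $|f|=1$;*
* *$f$ maps every pole of $\eta$ into $L^\circ\cup\{\infty\}$.*

*Then $\big\|\sum_{f(x)=\infty}\operatorname{Res}_x\eta\big\|<1$.*

*Proof.* Put $u=f$, and give $L(u)$ the Gauss absolute value with $|u|=1$. Write $\operatorname{Tr}_{L(t)/L(u)}\eta=\alpha+du\wedge\beta$. This form has seminorm $<1$ by Lemma 3.3.

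Traces of regular relative differentials are regular. So there is a monic $Q\in L^\circ[u]$ for which $Q\beta=\sum u^n\beta_n$ is a polynomial. Since $|Q|=1$, Lemma 3.2 gives $\|\beta_n\|<1$. The sum of residues in the statement equals
$$\sum_n\operatorname{Res}_{u=\infty}(u^n\,du/Q)\,\beta_n,$$
and these coefficients lie in $L^\circ$ because $Q$ is monic. ∎

Now fix a valued field $K$ and a function $f\in K(t)$ with
$$df/dt\ne0,\qquad |f(\infty)|=1.\tag{3}$$
A *valued point* is a point $s\in\mathbb P^1(L)$, where $L$ is a valued extension of $K$. Define three subgroups of $\Omega^j_{K(t)}$:

* $M_+$ consists of the forms $\omega$ regular on $\{f\ne\infty\}$ such that $\|s^*\omega\|<1$ for all valued points with $|f(s)|\le1$.
* $M_-$ is defined in the same way, with $1/f$ in place of $f$.
* $M_0$ consists of the forms $\omega$ regular on $\{f\ne0,\infty\}$ such that $\|s^*\omega\|<1$ for all valued points with $|f(s)|=1$.

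The sheaf $\Omega^j$ on $\mathbb P^1_K$ is $(\mathcal O\otimes\Omega^j_K)\oplus(\Omega^1_{\mathbb P^1/K}\otimes\Omega_K^{j-1})$, so $H^1(\mathbb P^1_K,\Omega^j)=\Omega^{j-1}_K$. For the affine cover $\{f\ne\infty\},\{f\ne0\}$, the class of a Čech cocycle $\omega$ is, up to sign,
$$\rho(\omega)=\sum_{f(x)=\infty}\operatorname{Res}_x\omega.$$
For $j=0$ we put $\rho=0$.

**Proposition 3.5.** *Let $\omega\in M_0$. Then $\|\rho(\omega)\|<1$. If $\rho(\omega)=0$, then $\omega\in M_++M_-$.*

*Proof.* The first assertion is Lemma 3.4.

If $\rho(\omega)=0$, then $\omega=\omega_++\omega_-$ with $\omega_+$ regular on $\{f\ne\infty\}$ and $\omega_-$ regular on $\{f\ne0\}$. Adjusting by an element of $\Omega^j_K$, we arrange that $\infty^*\omega_+=0$. Then $\infty^*\omega_-=\infty^*\omega$ has seminorm $<1$.

Let $s\in L$ be a valued point with $|f(s)|\le1$, and put $\eta=d\log(t-s)\wedge\omega$. This form satisfies the hypotheses of Lemma 3.4 over $L$. Indeed, an absolute value on $L(t)$ with $|f|=1$ makes $t$ a valued point, so $\|\eta\|\le\|\omega\|<1$ there. The poles of $\eta$ lie over $0$, $\infty$, $f(s)$ and $f(\infty)$.

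The form $d\log(t-s)\wedge\omega_-$ is regular along $f^{-1}(\infty)$. The residue theorem for $d\log(t-s)\wedge\omega_+$ and (2) therefore give
$$\sum_{f(x)=\infty}\operatorname{Res}_x\eta=\infty^*\omega_+-s^*\omega_+.$$
Hence $\|s^*\omega_+\|<1$, and $\omega_+\in M_+$.

The same argument with $1/f$ gives $\|\infty^*\omega_--s^*\omega_-\|<1$ whenever $|f(s)|\ge1$. So $\omega_-\in M_-$. ∎

## 4. Proof of Theorem A

Put $E^j(X)=\operatorname{cone}\big(R\Gamma(X,\Omega^j)\to\underline\Omega^j(X)\big)$. By Lemma 2.1, its restriction $\mathcal E_X$ to the Zariski site of $X$ has quasi-coherent cohomology sheaves.

**Proposition 4.1.** *For every valuation ring $V$, we have $E^j(V[t])=0$.*

*Proof.* If $V$ is a field, this is Lemma 2.1(a). In Steps 1–4, let $V$ have rank one, with fraction field $K$ and maximal ideal $\mathfrak m$, and fix $0\ne\pi\in\mathfrak m$. For a $V$-scheme $X$, put $X_0=X\otimes_VV/\mathfrak m$ and
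$$G(X)=\operatorname{fib}\big(\underline\Omega^j(X)\to\underline\Omega^j(X_0)\big).$$
Let $P=\mathbb P^1_V$.

*Step 1: passage to the Riemann–Zariski space.* A *model* is an integral scheme $Y$ with a projective birational map to $P$. It is flat and finitely presented over $V$. Its generic fibre is $\mathbb P^1_K$, and its special fibre has dimension one. The limit of all models is the space $Z$ of valuation rings $W$ of $K(t)$ that contain $V$. Let $q_Y:Z\to Y$ be the projections. Then $W=\varinjlim_Y\mathcal O_{Y,q_Y(W)}$.

Let $U\subset Y$ be a quasi-compact open subset. By (P1), $G(U)$ is unchanged when $U$ is pulled back to a dominating model. So $q_Y^{-1}U\mapsto G(U)$ defines a sheaf of complexes $\mathcal G$ on $Z$, with $R\Gamma(Z,\mathcal G)=G(P)$. By finitariness and Lemma 2.1(a), its stalk at $W$ is
$$G(W)=\Omega^j(W,\sqrt{\pi W}),$$
placed in degree zero. Thus $\mathcal G$ is an ordinary sheaf. By (P3), it is a subsheaf of the constant sheaf $\Omega^j_{K(t)}$.

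The underived direct images $q_{Y*}\mathcal G$ are quasi-coherent by Lemma 2.1(b), and $\mathcal G=\varinjlim q_Y^{-1}q_{Y*}\mathcal G$. Continuity of cohomology for limits of spectral spaces gives
$$H^iG(P)=\varinjlim_YH^i(Y,q_{Y*}\mathcal G).\tag{4}$$

*Step 2: the sections of $\mathcal G$.* Let $f$ satisfy (3). We claim that the sections of $\mathcal G$ on $\{W\ni f\}$, on $\{W\ni1/f\}$ and on their intersection are $M_+$, $M_-$ and $M_0$ respectively.

The rings $W\in Z$ that contain $K$ are the local rings of $\mathbb P^1_K$. They impose the regularity conditions.

For any other $W$, put $\mathfrak p=\sqrt{\pi W}$ and $\mathfrak q=\bigcap\pi^nW$. Then $W_{\mathfrak q}$ is the local ring of a point $x\in\mathbb P^1_K$, closed or generic. The ring $(W/\mathfrak q)_{\mathfrak p}$ makes $\kappa(x)$ a valued extension of $K$, so it defines a valued point $s$. By (1), a form $\omega$ regular at $x$ lies in $\Omega^j(W,\mathfrak p)$ if and only if $s^*\omega\in\Omega^j(W/\mathfrak q,\mathfrak p/\mathfrak q)$. By (1) and Lemma 3.1, this means $\|s^*\omega\|<1$.

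If $f\in W$, then $|f(s)|\le1$. Conversely, every valued point with $|f(s)|\le1$ comes from a valued residue field $\kappa(x)$. The preimage of $\kappa(x)^\circ$ in the local ring at $x$ is then a point of $Z$ that contains $f$. The same remarks apply to $1/f$, and the claim follows.

*Step 3: computation of $G(P)$.* Let $Y\subset\mathbb P^N_V$ be a model. By graded prime avoidance on the curve $Y_0$, there are homogeneous polynomials $a,b$ over $V$, of the same positive degree, which have no common zero on $Y_0$ and do not vanish at the specialization of $\infty$. By properness they have no common zero on $Y$.

The ratios $c/b$ with $\deg c=\deg b$ generate $K(t)$ over $K$. After replacing $a$ by some $a+\pi c$ if necessary, the function $f=a/b$ therefore satisfies (3).

The affine opens $\{b\ne0\}$ and $\{a\ne0\}$ cover $Y$. By Step 2, $R\Gamma(Y,q_{Y*}\mathcal G)$ is the complex $M_+\oplus M_-\to M_0$. Combining this with (4), Proposition 3.5 and Lemma 3.1, we find:

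* $H^iG(P)=0$ for $i\ge2$;
* restriction to $\mathbb P^1_K$ embeds $H^1G(P)$ in $\Omega^{j-1}(V,\mathfrak m)\subset\Omega_K^{j-1}$.

Restriction also embeds $H^0G(P)$ in $\Omega^j_K$. Evaluation at $\infty$ shows that the image lies in $\Omega^j(V,\mathfrak m)$.

The fibre of $R\Gamma(P,\Omega^j)\to R\Gamma(P_0,\Omega^j)$ has cohomology $\Omega^j(V,\mathfrak m)$ in degree $0$ and $\Omega^{j-1}(V,\mathfrak m)$ in degree $1$. Its map to $G(P)$ is compatible with the embeddings above, so it is a quasi-isomorphism. Since $E^j(P_0)=0$ by Lemma 2.1(a), we obtain $E^j(P)=0$.

*Step 4: from $\mathbb P^1$ to $\mathbb A^1$.* The local rings of $P$ are valuation rings, except at the closed points of $P_0$. So each cohomology sheaf of $\mathcal E_P$ is supported on the curve $P_0$ and has zero generic stalk there. It is therefore a direct sum of skyscraper sheaves. Now $R\Gamma(P,\mathcal E_P)=0$ forces $\mathcal E_P=0$. Hence $E^j(V[t])=0$.

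*Step 5: arbitrary rank.* Every valuation ring is a filtered union of valuation rings of finite rank, so we may induct on the rank. Let $\mathfrak p$ be a nonzero, nonmaximal prime of $V$. By Lemma 2.2 and (1), every $s\in V\setminus\mathfrak p$ acts invertibly on the fibre of
$$E^j(V[t])\to E^j((V/\mathfrak p)[t]).$$
The target is zero by induction. So $E^j(V[t])=E^j(V[t])\otimes_VV_{\mathfrak p}=E^j(V_{\mathfrak p}[t])$, which is also zero by induction. ∎

**Corollary 4.2.** *For every ring $A$,*
$$\underline\Omega^j(A)[t]\ \oplus\ \underline\Omega^{j-1}(A)[t]\,dt\ \xrightarrow{\ \sim\ }\ \underline\Omega^j(A[t]).$$

*Proof.* Both sides extend to finitary cdh sheaves in $\operatorname{Spec}A$. They agree on valuation rings by Proposition 4.1. Apply (P2). ∎

*Proof of Theorem A.* By Corollary 4.2, all the $E^j$ vanish on polynomial rings over a valuation ring. By Lemma 2.1(b) and Zariski descent, they vanish on smooth schemes over a valuation ring. A regular Noetherian $\mathbb F_p$-algebra is a filtered colimit of smooth ones by Popescu's theorem, so they also vanish on regular Noetherian schemes. The eh statement is Lemma 2.1(c). ∎

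## 5. Proof of Theorem B

Put $L\Omega^j_A=L\Lambda^jL_A$ and
$$C^j(A)=\operatorname{cone}\big(L\Omega^j_A\to\underline\Omega^j(A)\big).$$
This functor commutes with filtered colimits and satisfies the formula of Corollary 4.2.

Applying (P2) in each variable reduces Theorem B to valuation rings $V,W$ over $k$. By (P3), we have $L\Omega^j_{V\otimes_kW}=\bigoplus_{a+b=j}\Omega^a_V\otimes_k\Omega^b_W$. So we must prove
$$C^j(V\otimes_kW)=0.\tag{5}$$

**Lemma 5.1.** *If $R$ is perfect, then $C^j(R)=0$.*

*Proof.* The functor $X\mapsto\underline\Omega^j(X_{\rm perf})=\varinjlim_{\rm Frob}\underline\Omega^j(X)$ is a finitary cdh sheaf. Its value on a valuation ring $V$ is $0$ for $j>0$ and $V_{\rm perf}$ for $j=0$. By (P2) and (P5), it is $0$ for $j>0$ and $R\Gamma(X_{\rm perf},\mathcal O)$ for $j=0$. Since $L_R=0$, the lemma follows. ∎

The next lemma is a formal gluing statement in the spirit of [BM].

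**Lemma 5.2.** *Let $A\to B$ be a ring map. Let $I\subset A$ be generated by a finite sequence that is regular in both $A$ and $B$, and assume $A/I\cong B/IB$. Then*
$$C^j(A)\otimes^L_AA/I\ \simeq\ C^j(B)\otimes_B^LB/IB.$$

*Proof.* By base change, $L_{B/A}\otimes^L_AA/I=0$. The transitivity filtration then gives the corresponding assertion for $L\Omega^j$.

For $\underline\Omega^j$, we prove a statement that is stable under arbitrary base change: if $I=(g_1,\dots,g_r)$ and $A/I^n\cong B/I^nB$ for all $n$, then $\underline\Omega^j(A)\to\underline\Omega^j(B)$ becomes an equivalence after tensoring with the Koszul complex on the $g_i$.

By (P2) we may assume that $A=V$ is a valuation ring. Then $I$ is generated by one of the $g_i$, say $g$, and it suffices to compare the cones of multiplication by $g$. If $g=0$, then $B=V$. If $g$ is a unit, both cones vanish.

In the remaining case, Lemma 2.1(b) allows us to invert $1+gB$. Lemma 2.2 then allows us to divide by $\bigcap g^nB$. Neither operation changes the rings $B/g^n$. Now $B$ is $g$-adically separated and contains the valuation ring $\bar V=V/\bigcap g^nV$.

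Given $0\ne x\in B$, choose $n$ with $x\notin g^nB$, and write $x=v+g^{n+1}y$ with $v\in\bar V$. Then $v$ divides $g^n$, so $x$ is a unit times $v$. Hence $B$ is a valuation ring in which $g\neq0$.

By Lemma 2.1(a) and (P3), the two cones are $\Omega^j_V/g$ and $\Omega^j_B/g$. They agree, since they depend only on $V/g^2=B/g^2$. ∎

**Lemma 5.3.** *Let $W$ be a valuation ring over $k$, let $B\subset W$ be a finitely generated $k$-subalgebra, and let $n\ge1$. There is a finitely generated $k$-subalgebra $B^{[n]}\subset W$ containing $B$ with the following property. If $J$ is an ideal of a $k$-algebra $T$ with $J^n=0$, then for every $k$-algebra map $B^{[n]}\to T/J$, the restriction to $B$ lifts to $T$.*

*Proof.* By iteration it suffices to treat $n=2$. Write $W=P/\mathfrak a$, with $P$ a polynomial $k$-algebra on some set. The obstruction to lifting $B\to W$ to $P/\mathfrak a^2$ is the composite
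$$L_B\otimes_B^LW\to L_W\to\mathfrak a/\mathfrak a^2[1].$$
By (P3), the first arrow factors through $\Omega^1_B\otimes_BW\to\Omega^1_W$. This is a map from a finitely presented module to a flat one, so it factors through a finite free module. The obstruction therefore vanishes.

The lift factors through $P'/\mathfrak a'^2$, where $P'\subset P$ is a polynomial ring in finitely many of the variables and $\mathfrak a'=\mathfrak a\cap P'$. Take $B^{[2]}=P'/\mathfrak a'$. Any map $B^{[2]}\to T/J$ with $J^2=0$ lifts to a map $P'/\mathfrak a'^2\to T$. ∎

We prove (5) by induction on $j$, for all $V$ and $W$ at once. It is trivial for $j<0$. Assume it below $j$. Fix $V$, and put $D(A)=C^j(V\otimes_kA)$ for $k$-algebras $A$.

**Proposition 5.4.** *If $W\subset W'$ is as in (P4), then $H^iD(W)\to H^iD(W')$ is injective for all $i$.*

*Proof.* Let $\xi$ be in the kernel. There are finitely generated $k$-subalgebras $B_0\subset W$ and $B\subset W'$, with $B_0\subset B$, and a class $\xi_0\in H^iD(B_0)$ that maps to $\xi$ and dies in $H^iD(B)$.

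*Step 1: approximate homotopies.* Fix $n\ge1$. Choose $B_0^{[n]}\subset W$ by Lemma 5.3, and let $B_1\subset W'$ be generated by $B$ and $B_0^{[n]}$. Choose $B_1^{[n]}\subset W'$ by the same lemma. By (P4), $B_1^{[n]}$ lies in a subalgebra
$$W[y_n]=W[z]/(g_n),\qquad g_n=z^p-a_n,\quad a_n\in W.$$
So the inclusion $B_1\subset W[y_n]$ lifts to a $k$-algebra map $\psi_n:B_1\to W[z]/(g_n^n)$.

On $B_0^{[n]}$, the map $\psi_n$ agrees modulo $g_n$ with the inclusion of constants $\iota$. Let $e_0,e_1$ be the $W[z]$-algebra maps given by $u\mapsto0$ and $u\mapsto g_n$. The map
$$(e_0,e_1):\ W[z,u]/(g_n,u)^n\longrightarrow W[z]/(g_n^n)\times_{W[y_n]}W[z]/(g_n^n)$$
is surjective, because $(x,x+g_ny)$ is the image of $x+uy$. Its kernel lies in $(g_n,u)$, so its $n$-th power is zero. By the choice of $B_0^{[n]}$, there is a $k$-algebra map
$$h_n:B_0\to W[z,u]/(g_n,u)^n\quad\text{with}\quad e_0h_n=\iota,\quad e_1h_n=\psi_n|_{B_0}.$$

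*Step 2: a formal homotopy.* Let $W^*$ be the ultrapower of $W$ for a nonprincipal ultrafilter on $\mathbb N$. It is a valuation ring. Let $a\in W^*$ be the class of $(a_n)_n$, and put
$$g=z^p-a,\qquad S=W^*[z],\qquad T=S[u],\qquad Q=S/(g)=T/(g,u).$$
Let $\hat S$ be the $g$-adic completion of $S$, and let $\hat T=\hat S[[u]]$.

For fixed $l$, the ring $W[z]/(g_n^l)$ is free over $W$ on the elements $z^bg_n^c$ with $b<p$ and $c<l$. So the ultraproduct of these rings over $n$ is $S/(g^l)$. Likewise the ultraproduct of the rings $W[z,u]/(g_n,u)^l$ is $T/(g,u)^l$.

Take the ultraproducts of the maps $\psi_n|_B$ and $h_n$ at level $l$, and then the limit over $l$. We obtain $k$-algebra maps
$$\psi:B\to\hat S,\qquad h:B_0\to\hat T,\qquad e_0h=\iota,\qquad e_1h=\psi|_{B_0},$$
where $e_0,e_1:\hat T\to\hat S$ send $u$ to $0$ and to $g$.

*Step 3: the class dies in $W^*$.* For a $k$-algebra $A$ with a map to $Q$, put $\bar D(A)=D(A)\otimes^L_AQ$. By the induction hypothesis, $C^{j-1}$ and $C^{j-2}$ vanish on $V\otimes_kW^*$. Corollary 4.2 therefore gives
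$$D(S)=D(W^*)\otimes_{W^*}S,\qquad D(T)=D(W^*)\otimes_{W^*}T.$$
Lemma 5.2 applies to $V\otimes_kS\to V\otimes_k\hat S$ with the sequence $(g)$, and to $V\otimes_kT\to V\otimes_k\hat T$ with the sequence $(u,g)$. So the structure maps $W^*\to\hat S$ and $W^*\to\hat T$ induce equivalences on $\bar D$.

Both $e_0$ and $e_1$ are maps of $W^*$-algebras over $Q$. They therefore induce the same map on $H^i\bar D$. It follows that $\iota_*\xi_0$ and $(\psi|_{B_0})_*\xi_0$ have the same image in
$$H^i\bar D(\hat S)=H^iD(W^*)\otimes_{W^*}Q.$$
The first image is $\xi\otimes1$. The second is zero, because $\xi_0$ dies in $H^iD(B)$. Since $Q$ is free over $W^*$ on $1,z,\dots,z^{p-1}$, the class $\xi$ dies in $H^iD(W^*)$.

*Step 4: the class dies in $W$.* The class $\xi_0$ dies in $H^iD(B_2)$ for some finitely generated $B_0$-subalgebra $B_2\subset W^*$. This algebra is finitely presented over $B_0$. A finite system of polynomial equations over $W$ that has a solution in $W^*$ has one in $W$. So there is a $B_0$-algebra map $B_2\to W$, and $\xi=0$. ∎

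The ring $W_{\rm perf}$ is a filtered union of finite towers of extensions as in (P4). Applying Proposition 5.4 to each factor in turn gives an injection
$$H^iC^j(V\otimes_kW)\hookrightarrow H^iC^j(V_{\rm perf}\otimes_kW_{\rm perf}).$$
The target is zero by Lemma 5.1. This proves (5), and with it Theorem B. ∎

## 6. Proof of Theorem C

We induct on $\dim X$. The abstract blow-up sequences reduce us to integral $X$. In this section a *model* is an integral scheme that is proper and birational over $X$.

**Claim.** *For every model $Y$ there is a map of models $\phi:Y'\to Y$ such that $\phi^{-1}\mathcal H^i(\mathcal E_Y)\to\mathcal H^i(\mathcal E_{Y'})$ is zero for all $i$.*

Let $W$ be a valuation ring of $k(X)$ whose centre lies in an affine open $\operatorname{Spec}B\subset Y$. By $U(d)$, the inclusion $B\subset W$ factors as $B\to A\to W$ with $A$ smooth over $k$. Let $\Sigma\subset W$ be the image of a finite set of generators of $A$.

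The Riemann–Zariski space of $Y$ is quasi-compact. So we can choose finitely many triples $(B,A,\Sigma)$ such that every valuation ring centred on $Y$ contains one of the sets $\Sigma$. Choose $Y'\to Y$ on which every element of these sets defines a morphism to $\mathbb P^1$.

Let $y'\in Y'$. Choose a valuation ring $W$ of $k(X)$ dominating $\mathcal O_{Y',y'}$, and a triple with $\Sigma\subset W$. By the choice of $Y'$, we have $\Sigma\subset\mathcal O_{Y',y'}$. Thus $\phi(y')\in\operatorname{Spec}B$, and $B\to\mathcal O_{Y',y'}$ factors through $A$.

Theorem A gives $E^j(A)=0$. So $H^iE^j(B)$ maps to zero in the stalk at $y'$. The stalk at $\phi(y')$ is a localization of $H^iE^j(B)$, which proves the Claim.

Apply the Claim $d+1$ times, starting from $X$, to obtain a model $Y\to X$. On each model, the spectral sequence $H^a(-,\mathcal H^b\mathcal E)\Rightarrow H^{a+b}E^j$ is concentrated in $0\le a\le d$. Each of the $d+1$ pullbacks raises the associated filtration by one. Hence $H^iE^j(X)\to H^iE^j(Y)$ is zero.

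It follows that the image of $H^i\underline\Omega^j(X)\to H^i\underline\Omega^j(Y)$ lies in the image of $H^i(Y,\Omega^j_Y)$, which is a finite $R$-module. The kernel is finite by induction and the abstract blow-up sequence for $Y\to X$, whose other terms involve schemes of smaller dimension. So $H^i\underline\Omega^j(X)$ is finite.

For a variety $X$ with compactification $\bar X$, Lemma 2.1(c) gives
$$R\Gamma_c(X_{\rm eh},\Omega^j)=\operatorname{fib}\big(\underline\Omega^j(\bar X)\to\underline\Omega^j(\bar X\setminus X)\big).$$
The last assertion of the theorem follows. ∎

## 7. Applications

We first record an unconditional bound. For a variety $X$,
$$H^i\underline\Omega^j(X)=0\quad\text{if }i>\dim X\text{ or }j>\dim X.\tag{6}$$
The bound on $i$ is the bound on cdh cohomological dimension [SV]. For $j>\dim X$, induct on the dimension and reduce to integral $X$. Then $\underline\Omega^j$ is unchanged by modifications of open subsets of $X$. As in Step 1 of §4, it is the cohomology of a sheaf on the Riemann–Zariski space, with stalks $\Omega^j_W\subset\Omega^j_{k(X)}=0$.

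### Milne's correcting factor

*Proof of Corollary D.* The derived de Rham complex commutes with inverse images of topoi [Mo, Lemma 2.1]. So $\mathcal L_n$ is the eh sheafification of $A\mapsto L\Omega^*_{A/\mathbb Z}/F^n$.

The Hodge filtration on this presheaf has graded pieces $L\Lambda^mL_{A/\mathbb Z}[-m]$ for $0\le m<n$. Use the transitivity triangle $A[1]\to L_{A/\mathbb Z}\to L_A$ and the identity $L\Lambda^r(A[1])=A[r]$ from [Il]. These refine the Hodge filtration to a natural finite filtration. Its graded pieces are the complexes $L\Omega^j_A[-j]$ for $0\le j<n$, each occurring $n-j$ times.

By (P2) and (P3), the map $L\Omega^j\to\Omega^j$ becomes a quasi-isomorphism after cdh sheafification, hence after eh sheafification. So $\mathcal L_n$ has a finite filtration whose graded pieces are the sheaves $\Omega^j_{\rm eh}[-j]$, with multiplicity $n-j$.

Part (1) now follows from Theorem A. Part (2) follows from (6) and the multiplicativity of Euler characteristics. Part (3) is Theorem C. ∎

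### Integral crystalline cohomology of arbitrary varieties

Let $\mathrm{Cr}$ be derived crystalline cohomology over $W(k)$, that is, the $p$-completed left Kan extension of crystalline cohomology from polynomial $k$-algebras. It agrees with crystalline cohomology on smooth algebras. Its reduction $\mathrm{Cr}/p$ is derived de Rham cohomology. This reduction has an exhaustive multiplicative conjugate filtration, whose graded pieces are Frobenius twists of $L\Omega^j[-j]$ [Bh, §3].

For a variety $X$, sheafify $\mathrm{Cr}/p^r$ for the eh topology and define
$$R\Gamma_c(X/W(k))=R\varprojlim_rR\Gamma_c(X_{\rm eh},\mathrm{Cr}/p^r).$$
By construction, this theory has exact triangles for open–closed decompositions.

**Corollary E.**

1. *For smooth proper $X$, the complex $R\Gamma_c(X/W(k))$ is the crystalline cohomology of $X$, including its torsion.*
2. *For all varieties $X$ and $Y$,*
$$R\Gamma_c(X/W(k))\,\widehat\otimes^L_{W(k)}\,R\Gamma_c(Y/W(k))\simeq R\Gamma_c(X\times Y/W(k)).$$
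3. *If $U(\dim X)$ holds, then $R\Gamma_c(X/W(k))$ is a perfect complex.*

*Proof.* All these complexes are derived $p$-complete, so each assertion can be checked modulo $p$. As in the preceding proof, the sheafified conjugate filtration has graded pieces $\Omega^j_{\rm eh}[-j]$, up to Frobenius twist. By (6), only finitely many of them contribute.

Parts (1) and (3) now follow from Theorems A and C. For proper $X$ and $Y$, part (2) follows from Theorem B. The general case follows by choosing compactifications and applying Mayer–Vietoris to the two closed pieces of the boundary of the product. ∎
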